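\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Local Rectification of Homotopy Inner Products]
{Local Rectification of Homotopy Inner Products and Simplicial
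Chern--Simons Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when Poincar\'e duality on the cochains of a triangulated
manifold can be made strict by local formulas. Let $\g$ be a finite
dimensional algebra with a nondegenerate invariant inner product over a
cyclic quadratic Koszul operad. We prove that the $\g$-valued forms on
oriented $n$-manifolds have a local, finite dimensional, strictly cyclic
model if and only if $n$ is even or the inner product of $\g$ is zero in the
Witt group. In particular, the homotopy commutative inner product on cochains
can be rectified locally exactly in even dimensions. As an application, we
show that Chern--Simons theory has a local simplicial version, satisfying the
quantum master equation to all orders, if and only if the same Witt class
vanishes.
\end{abstract}

\maketitle

\tableofcontents

The cochains of an oriented triangulated manifold carry a homotopy inner
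product, which is built one simplex at a time. This was shown by Tradler and
Zeinalian \cite{TZ} for the associative operad. Longoni and Tradler \cite{LT}
defined homotopy inner products over any cyclic quadratic Koszul operad and
treated the commutative case. Such a structure is local, but its pairing is
invariant and invertible only up to homotopy. Passing to cohomology gives a
strictly invariant and invertible pairing \cite{HL,KS}, at the price of
locality. One would like to have both properties on one finite dimensional
complex.

For the Lie operad in dimension three, this is the classical part of the
problem of constructing a simplicial Chern--Simons theory in the
Batalin--Vilkovisky (BV) formalism. Mn\"ev \cite{M1} traces the question of a
combinatorial Chern--Simons theory to Atiyah, and the simplicial approach to
Losev. The corresponding problem for $BF$ theory was solved in \cite{M2,CMR},
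and the Chern--Simons case is part of the first open question in \cite{CMR}.
In the one-dimensional model of Alekseev and Mn\"ev \cite{AM}, the pairing is
strict but the higher operations are not local.

We show that the answer is governed by a single invariant. Call a
nondegenerate symmetric form \emph{split} if it has an isotropic subspace of
half the dimension. Our main result, Theorem~\ref{main}, says that \emph{the
forms on $n$-manifolds with values in an algebra $\g$ have a strict local
model if and only if $n$ is even or $\g$ is split}. In the remaining cases no
choice of auxiliary fields helps, and the obstruction is already present in
the linear theory. Theorem~\ref{cs} then says that \emph{a local simplicial
Chern--Simons theory exists, to all loop orders, if and only if $\g$ is
split}. So there is one for $\mathfrak{sl}_N(\C)$ exactly when $N$ is odd, and
there is none with real coefficients for a compact simple group. Here
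``local'' means that each Taylor coefficient is given by a formula of finite
range, the same for all triangulations. In our constructions the range grows
with the order of the coefficient; see Remark~\ref{scope}.

The closest earlier negative result known to us is that of Berruto, Diamantini
and Sodano \cite{BDS}, an analogue of the Nielsen--Ninomiya theorem
\cite{NN}. It concerns parity odd actions for one abelian gauge field on the
cubic lattice. We assume no symmetry and allow arbitrary extra fields. The
input for this is the Novikov--Ranicki splitting of the $L$-theory of Laurent
polynomial rings; Witt groups enter lattice models in a related way in
\cite{H}. On the positive side, the use of the dual cell complex for half of
the fields is taken from $BF$ theory \cite{Ad,M2}. Our construction in even
dimensions is modeled on Ranicki's instant surgery obstruction \cite{R2}
(compare \cite{RS}), and the use of propagators of small support follows
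Costello \cite{C}.

The paper is arranged as follows. Section~\ref{sec:local} makes locality
precise, proves Poincar\'e duality in this sense, and recalls the symplectic
calculus of a cyclic operad. (For operads we use the terminology of
\cite{GiK,GeK,LT}.) In Section~\ref{sec:strict} we define strict local models
and prove the main theorem, first for complexes
(Proposition~\ref{linear}) and then for algebras
(Proposition~\ref{rectify}). The obstruction, Theorem~\ref{nogo}, is proved at
the end of that section. Section~\ref{sec:cs} contains the quantization in
dimension three.

\section{Cochains, Pairings and Locality}\label{sec:local}

The first two subsections concern linear algebra over a triangulation. The
third one gives a Darboux lemma which preserves locality.

\subsection{Local Rules}

We work over a field $k$ of characteristic $0$, and differentials have degree
$+1$. Fix $n\geq1$. The letter $K$ stands for a closed oriented combinatorial
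$n$-manifold. The distance between two simplices is the distance of their
barycenters in the $1$-skeleton of the barycentric subdivision. The
\emph{$R$-neighborhood} of a simplex is the union of the closed $n$-simplices
at distance at most $R+1$ from it.

\begin{Def}[Range]
A \emph{space over $K$} is a finite dimensional graded vector space
$V=\bigoplus_\sigma V_\sigma$, where $\sigma$ runs through the simplices of
$K$. A tensor on such spaces, for instance a linear map or a multilinear form,
has \emph{range $\leq R$} if each of its nonzero components involves only
simplices at mutual distance at most $R$.
\end{Def}

\begin{Def}[Rule]
A \emph{standard space} is a finite direct sum of copies of the cochain groups
$C^p(K)$, each placed in some degree, with a list of summands that does not
depend on $K$. A family of tensors on standard spaces, one for each $K$, is a
\emph{rule} if there is an $R$ with the following properties. All the tensors
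have range $\leq R$. Moreover, every orientation preserving isomorphism from
the $R$-neighborhood of $\sigma\in K$ to that of $\sigma'\in K'$, taking
$\sigma$ to $\sigma'$, identifies the components involving $\sigma$ with those
involving $\sigma'$.
\end{Def}

We use the same word for other objects, such as differential forms, whose
restriction to a simplex is determined in this way by a neighborhood of
bounded radius.

The oriented simplices identify $C^p(K)$ with its dual, so the dual of a
standard space is standard. Sums, composites and transposes of rules are
rules. More generally, so is the contraction of finitely many rules along a
connected graph. In particular, standard spaces and linear rules form an
additive category $\mathcal R$ with a duality. A homotopy equivalence of
complexes in $\mathcal R$ is called a \emph{local equivalence}.

\subsection{Local Poincar\'e Duality}

\begin{Def}[Pairing]
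A \emph{pairing} on a complex is a graded symmetric bilinear form, nonzero
only when $|x|+|y|=n$, with
$\la dx,y\ra+(-1)^{|x|}\la x,dy\ra=0$. A \emph{homotopy} between two pairings
is a graded symmetric form $\beta$ such that their difference is
$\beta(dx,y)+(-1)^{|x|}\beta(x,dy)$.
\end{Def}

Let $C$ be the cochain complex of $K$, and let $\Omega$ be the algebra of
piecewise polynomial forms. We write $W\colon C\to\Omega$ for the Whitney map
and $\rho\colon\Omega\to C$ for integration over simplices. Dupont's homotopy
$s$ satisfies
\begin{equation}\label{dupont}
\rho W=1,\qquad 1-W\rho=ds+sd,
\end{equation}
and all three maps are defined on each simplex, compatibly with restriction to
faces \cite{D,CG}. By averaging, we may take $s$ to commute with the
permutations of the vertices. The complex $C$ has the pairing
\[
\varphi(c,c')=\int_K Wc\wedge Wc',
\]
which is a rule. Put $D^i=(C^{n-i})^*$, with
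$(de)(c)=-(-1)^{|e|}e(dc)$. We also write $\varphi$ for the chain map
$C\to D$, $c\mapsto\varphi(c,\cdot)$.

\begin{Lem}\label{pd}
The map $\varphi\colon C\to D$ is a local equivalence.
\end{Lem}

\begin{proof}
We may assume $k=\Q$. Up to signs and reindexing, $C$ is the chain complex of
the dual cell decomposition of $K$, and $D$ is the chain complex of $K$. The
barycentric subdivision subdivides both. By the acyclic carrier theorem, the
two subdivision maps have homotopy inverses, with inverses and homotopies
carried by closed cells. This gives a homotopy equivalence
$\varphi'\colon C\to D$ for which all the data have range bounded in terms of
$n$.

Both $\varphi$ and $\varphi'$ send the cochain dual to $\sigma$ to a chain in
the closed star of $\sigma$. Both preserve the augmentation, since the Whitney
form of a positively oriented $n$-simplex has integral $1$. Stars are acyclic,
so there is a homotopy from $\varphi$ to $\varphi'$ carried by stars. Hence
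the mapping cone $(Z,\partial)$ of $\varphi$ has a contraction of range
$\leq R_0$, with $R_0$ independent of $K$.

We now construct a contraction $h$ which is a rule, by descending induction on
the degree. Let $z\in Z^i$ be a basis element at $\sigma$, and suppose that $h$
is defined in degrees $>i$. Then $z-h\partial z$ is a cocycle supported within
a distance $R_i$ of $\sigma$, where $R_i$ is independent of $K$. It therefore
has a primitive supported within distance $R_i+R_0$. Let $hz$ be the shortest
such primitive, for the Euclidean norm given by the oriented simplices. It is
unique and rational, and it depends only on a neighborhood of $\sigma$ of
bounded radius.
\end{proof}

\subsection{Differential Forms over a Cyclic Operad}\label{ssec:forms}

We recall the calculus of Kontsevich \cite{K1}; see \cite{G} for general
operads. Let $\cO$ be a cyclic quadratic Koszul operad. As in \cite{GeK,LT},
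the cyclic permutation acts trivially on $\cO(2)$, and the dual operad $\cO^!$
is again cyclic. A symmetric form on an algebra is then \emph{invariant} if
$\la\mu(x,y),z\ra$ is graded cyclically symmetric for each binary operation
$\mu$.

Let $V$ be a finite dimensional graded space, let $X$ be the dual of $V[1]$,
and let $A$ be the completed free $\cO^!$-algebra on $X$. A \emph{vector
field} is a continuous derivation of $A$. A homotopy $\cO$-algebra structure
on $V$ is a vector field $Q$ of degree $1$ with $Q^2=0$.

\begin{Def}[Forms]
Let $A'$ be the completed free $\cO^!$-algebra on $X\oplus\delta X$, where
$\delta$ has degree $1$. A \emph{form} is an element of the target of the
universal symmetric invariant bilinear form on $A'$. It is a \emph{$p$-form}
if it has degree $p$ in $\delta X$. Its \emph{length} is the total number of
letters.
\end{Def}

Derivations of $A'$ act on forms. This defines the differential $\delta$, the
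contractions $\iota_\xi$ and the Lie derivatives $L_\xi$, and they satisfy the
Cartan formulas. The $2$-forms of length $2$ are closed, and they are the same
as the graded symmetric bilinear forms on $V$. Reading the letter from
$\delta X$ as the output of an operation identifies the $1$-forms with
$\delta X\otimes A$. Hence, if $\omega_0$ comes from a nondegenerate pairing,
then $\xi\mapsto\iota_\xi\omega_0$ is a bijection from vector fields to
$1$-forms. Its inverse is contraction with the inverse pairing.

\begin{Def}[Strictly Cyclic Algebra]
A homotopy $\cO$-algebra $(V,Q)$ with a nondegenerate pairing $\omega_0$ is
\emph{strictly cyclic} if $L_Q\omega_0=0$.
\end{Def}

This says that all the higher operations are cyclically invariant. In the
language of \cite{LT}, the pairing is a homotopy inner product without higher
components.

If $\fa$ is a differential graded $\cO$-algebra, then $\fa\widehat\otimes A$
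and $\fa\widehat\otimes A'$ are Lie algebras \cite{GiK}. A \emph{homotopy
morphism} from $(V,Q)$ to $\fa$ is an element
$F\in\fa\widehat\otimes A$ of degree $1$ with
\begin{equation}\label{mc}
(d+Q)F+\tfrac12[F,F]=0 .
\end{equation}
Suppose that $\fa$ has an invariant pairing. The bracket is a sum of products
of a binary operation of $\cO$ with one of $\cO^!$. Thus
$\fa\widehat\otimes A'$ has an invariant pairing with values in forms, and we
put
\[
\omega_F=\tfrac12\la\delta F,\delta F\ra .
\]
This is a closed $2$-form. Its part of length $2$ is the pullback of the
pairing of $\fa$ along the linear part $F_1$ of $F$. Applying $\delta$ to
\eqref{mc} gives $(d+L_Q)\delta F=-[F,\delta F]$. Since $\delta F$ is even, it
follows that
\begin{equation}\label{inv}
L_Q\omega_F=\pm\la[F,\delta F],\delta F\ra
=\pm\la F,[\delta F,\delta F]\ra=0 .
\end{equation}

When $V$ is a standard space, we call a form, a vector field or a morphism
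\emph{local} if each of its Taylor coefficients is a rule.

\begin{Lem}\label{darboux}
Let $V$ be a standard space, and let $\omega$ be a local closed homogeneous
$2$-form. Suppose that its part $\omega_0$ of length $2$ is nondegenerate, and
that the inverse of $\omega_0$ is a rule. Then a local automorphism of $A$,
with linear part the identity, takes $\omega$ to $\omega_0$.
\end{Lem}

\begin{proof}
We follow the proof of the formal Darboux theorem \cite{K1}. Let $\omega_m$ be
the shortest nonzero term of $\omega-\omega_0$, of length $m\geq3$, and let
$\mathsf E$ be the Euler vector field. Then
$m\omega_m=\delta\iota_{\mathsf E}\omega_m$. Define a vector field $\xi$ of
degree $0$ by $\iota_\xi\omega_0=-\frac1m\iota_{\mathsf E}\omega_m$. It is a
contraction of $\omega_m$ with the inverse pairing, so it is a rule. We have
$L_\xi\omega_0=-\omega_m$, so $\exp(L_\xi)\omega-\omega_0$ has only terms of
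length $>m$. Now iterate. Each Taylor coefficient of the infinite composite,
and of its inverse, is a finite sum of connected contractions of rules.
\end{proof}

\section{Strict Inner Products on Triangulated Manifolds}\label{sec:strict}

After stating the main theorem, we construct models in subsections
\ref{ssec:linear} and \ref{ssec:rect}. Examples follow in subsection
\ref{ssec:ex}, and the obstruction is established in subsection
\ref{ssec:nogo}.

\subsection{Strict Local Models}

Let $\g$ be a finite dimensional ungraded vector space with a nondegenerate
symmetric form $(\,,\,)$. It is split exactly when $\g=\fl\oplus\fl'$ for two
isotropic subspaces, or equivalently when its class in the Witt group of $k$
is zero. We write $\varphi_\g$ for the product pairing on $C\otimes\g$.

\begin{Def}[Linear Model]\label{def:linear}
A \emph{linear model} for $\g$ on $K$ consists of
\begin{itemize}
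\item a complex $V$ over $K$ with a nondegenerate pairing $\la\,,\ra$,
\item chain maps $a\colon C\otimes\g\to V$ and $j\colon V\to C\otimes\g$,
\item homotopies $aj\simeq1$, $ja\simeq1$ and
$a^*\la\,,\ra\simeq\varphi_\g$.
\end{itemize}
It has \emph{range $\leq R$} if all these data, including the differential and
the inverse pairing, have range $\leq R$. A \emph{local linear model} is a
family of linear models, one for each $K$, in which $V$ is standard and all
these data are rules.
\end{Def}

Now let $\g$ be an $\cO$-algebra for which $(\,,\,)$ is invariant. Then
$\Omega\otimes\g$ is a differential graded $\cO$-algebra, and integration
gives it an invariant pairing.

\begin{Def}[Strict Local Model]
A \emph{strict local model} for $\g$ is a local linear model $V$, with pairing
$\omega_0$, together with
\begin{itemize}
\item a local homotopy $\cO$-algebra structure $Q$ on the complex $V$, which
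is strictly cyclic,
\item a local homotopy morphism $F$ from $(V,Q)$ to $\Omega\otimes\g$, with
$F_1=Wj$,
\item a local closed $2$-form $\beta$ with $\omega_0=\omega_F+L_Q\beta$.
\end{itemize}
\end{Def}

The last two items say that $V$ is equivalent to $\Omega\otimes\g$ as a
homotopy algebra with inner product.

\begin{Thm}\label{main}
Let $\cO$ be a cyclic quadratic Koszul operad, and let $\g$ be a finite
dimensional $\cO$-algebra with a nondegenerate symmetric invariant form. For
every $n\geq1$, the following are equivalent.
\begin{enumerate}
\item There is a strict local model for $\g$ on $n$-manifolds.
\item There is an $R$ such that every $K$ of dimension $n$ has a linear model
for $\g$ of range $\leq R$.
\item Either $n$ is even, or $\g$ is split.
\end{enumerate}
\end{Thm}

Clearly (1) implies (2). Propositions \ref{linear} and \ref{rectify} show that
(3) implies (1). The remaining implication follows from a more precise
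statement. Let $T_N$ be the torus $\R^n/N\Z^n$, for $N\geq3$, with the
standard $\Z^n$-periodic triangulation.

\begin{Thm}\label{nogo}
Suppose that $n$ is odd and $\g$ is not split. For every $R$ there is an $N_0$
such that $T_N$ has no linear model for $\g$ of range $\leq R$ when
$N\geq N_0$.
\end{Thm}

No translation invariance is assumed here, and there is no bound on the
dimensions or the degrees of the spaces $V_\sigma$. We postpone the proof to
subsection \ref{ssec:nogo}.

\subsection{Construction of Linear Models}\label{ssec:linear}

\begin{Prop}\label{linear}
If $n$ is even or $\g$ is split, then there is a local linear model for $\g$
with $a^*\la\,,\ra=\varphi_\g$.
\end{Prop}

\begin{proof}
Suppose first that $\g=\fl\oplus\fl'$, with $\fl$ and $\fl'$ isotropic. Put
\begin{equation}\label{split}
V=(C\otimes\fl)\oplus(D\otimes\fl'),\qquad
\la e\otimes y,c\otimes x\ra=e(c)\,(y,x),
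\end{equation}
where the two summands are isotropic and the pairing is extended by symmetry.
The pairing and its inverse have range $0$. The map $a=1\oplus\varphi$ is an
isometry, and it is a local equivalence by Lemma~\ref{pd}.

Now let $n=2m$. It suffices to treat $\g=k$, since we can then tensor with
$\g$. We first work in the idempotent completion of $\mathcal R$. The cone of
$\varphi$ is
\[
Z^i=C^i\oplus D^{i-1},\qquad\partial(c,e)=(-dc,\varphi c+de).
\]
It is contractible by Lemma~\ref{pd}. Hence the images
$B^i=\partial Z^{i-1}$ exist as direct summands, they agree with the kernels
of $\partial$, and
\begin{equation}\label{splitting}
Z^i\cong B^i\oplus B^{i+1}.
\end{equation}
We write $[c,e]$ for $\partial(c,e)\in B^{m+1}$. Let $V$ be the complex
\[
D^0\to\cdots\to D^{m-1}\to B^{m+1}\to C^{m+1}\to\cdots\to C^n,
\]
with $B^{m+1}$ in degree $m$. The two middle arrows are $e\mapsto[0,e]$ and
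$[c,e]\mapsto dc$. Define chain maps $a\colon C\to V$ and $b\colon V\to D$ by
the table
\[
\begin{array}{c|ccc}
 &\text{degree}<m&\text{degree }m&\text{degree}>m\\ \hline
a&\varphi&c\mapsto[c,0]&1\\
b&1&[c,e]\mapsto\varphi c+de&\varphi
\end{array}
\]
For $a$, the chain map property uses $[dc,0]=[0,\varphi c]$. We have
$ba=\varphi$.

We claim that $b$ is a homotopy equivalence. The complexes are bounded, so it
is enough to show that $b$ is a quasi-isomorphism after applying
$\Hom(Y,\cdot)$ for every object $Y$. By \eqref{splitting}, this functor
preserves the kernels and images of $\partial$, so we may compute with
elements. In degrees below $m$, the cohomology of $V$ is that of $D$. In
degrees above $m$ it is that of $C$, and $b$ acts as $\varphi$. In degree $m$,
the cocycles are the pairs $(0,e')$ with $de'=0$, and the coboundaries are the
pairs $(0,de)$. So $b$ induces an isomorphism there too. This proves the
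claim, and it follows that $a$ is a homotopy equivalence.

Next consider the $(-1)^m$-symmetric form on $Z^m$ given by
\begin{equation}\label{middle}
\big((c,e),(c',e')\big)\longmapsto
\varphi(c,c')+(de)(c')+(-1)^m(de')(c).
\end{equation}
Its adjoint $Z^m\to(Z^m)^*=C^{m+1}\oplus D^m$ is $\partial$, up to a sign on
the first summand. Hence the adjoint is the split projection onto $B^{m+1}$,
followed by a split injection. Comparing this factorization with its transpose
shows that \eqref{middle} descends to a form on $B^{m+1}$ whose adjoint is an
isomorphism. We use this form in degree $m$, and we set $\la e,c\ra=e(c)$ for
$e\in D^i$ and $c\in C^{n-i}$ with $i<m$. For $e\in D^{m-1}$ we have
\[
\la[0,e],[c',e']\ra=(de)(c')=-(-1)^{m-1}\la e,dc'\ra .
\]
In the other degrees, compatibility with $d$ follows from the definition of
$D$ and from symmetry. So we have an invertible pairing on $V$, and $a$ is an
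isometry.

It remains to make the middle term standard. Put
$G=Z^{m-1}\oplus Z^{m-3}\oplus\cdots$ and
$G'=Z^m\oplus Z^{m-2}\oplus\cdots$, ignoring degrees. By \eqref{splitting},
$B^{m+1}\oplus G\cong G'$. Add to $V$ the contractible complexes
$G\xrightarrow{1}G$ in degrees $m-1,m$, and its dual in degrees $m,m+1$, paired
with each other. The middle term is now isomorphic to the standard space
$G'\oplus G^*$. After transport along this isomorphism, all the data lie in
$\mathcal R$.
\end{proof}

\subsection{Rectification of the Higher Operations}\label{ssec:rect}

\begin{Prop}\label{rectify}
Every local linear model for the $\cO$-algebra $\g$ extends to a strict local
model.
\end{Prop}

\begin{proof}
Write $1-ja=dh_0+h_0d$, and set
\[
i=Wj,\qquad p=a\rho,\qquad h=s+Wh_0\rho .
\]
By \eqref{dupont}, $i\colon V\to\Omega\otimes\g$ is a quasi-isomorphism and
$1-ip=dh+hd$. In this situation, the homotopy transfer theorem
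\cite[Section~10.3]{LV} gives a homotopy $\cO$-algebra structure $Q$ on $V$ and
a homotopy morphism $F$ with $F_1=i$. Their Taylor coefficients are finite
sums over trees, decorated by $i$, $p$, $h$ and the operations of
$\Omega\otimes\g$. The maps $W$, $\rho$, $s$ and the wedge product are defined
on each simplex, while $a$, $j$, $h_0$ are rules. Hence $Q$, $F$ and
$\omega_F$ are local.

The part of length $2$ of $\omega_F$ is $j^*\varphi_\g$. The data of the linear
model give homotopies
\[
j^*\varphi_\g\simeq(aj)^*\omega_0\simeq\omega_0,
\]
which are rules and can be symmetrized. Thus there is a local $2$-form $\beta$
of length $2$ such that
\[
\omega=\omega_F+L_Q\beta
\]
has leading term $\omega_0$. This form is local and closed, and
$L_Q\omega=0$ by \eqref{inv}. Apply the automorphism of Lemma~\ref{darboux} to
$Q$, $F$ and $\beta$. It does not change the linear parts of $Q$ and $F$. The
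new data are local, and they satisfy $\omega_0=\omega_F+L_Q\beta$ and
$L_Q\omega_0=0$.
\end{proof}

\subsection{Examples}\label{ssec:ex}

\begin{Exa}[$\mathcal Comm$, $\mathcal Assoc$]
Take $\g=k=\Q$. This is the situation of \cite[Proposition~2.18]{LT} and of
\cite{TZ}. In even dimensions we obtain local rational formulas for a finite
dimensional, strictly cyclic, homotopy commutative model of every closed
oriented combinatorial manifold. In odd dimensions there are no such formulas,
even for the underlying homotopy associative algebra and over any extension of
$\Q$.
\end{Exa}

\begin{Exa}[$\mathcal Lie$]\label{lie}
Over $\R$, a form is split when its signature is zero. This excludes the
compact simple Lie algebras. It includes
$\mathfrak h\ltimes\mathfrak h^*$, and $\mathfrak h\oplus\mathfrak h$ with
opposite forms on the two summands, and $\mathfrak{sl}_2(\C)$ as a real Lie
algebra. Over $\C$, a form is split when its dimension is even. The subspaces
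$\fl$ and $\fl'$ in \eqref{split} need not be subalgebras.
\end{Exa}

In general the model \eqref{split} is not invariant under the adjoint action.
For semisimple Lie algebras this cannot be repaired, even when they are split.

\begin{Cor}
Let $n$ be odd and let $\g\neq0$ be a semisimple Lie algebra with a
nondegenerate invariant form. For fixed $R$ and large $N$, there is no linear
model on $T_N$ of range $\leq R$ in which $\g$ acts on each $V_\sigma$ and all
the data are equivariant.
\end{Cor}

\begin{proof}
We may assume that $k$ is algebraically closed. A simple ideal $\mathfrak s$
occurs once in the adjoint representation, and it is self-dual by its Killing
form. Hence $\Hom_\g(\mathfrak s,\cdot)$ turns an equivariant model into a
linear model of the same range for a one-dimensional space. This contradicts
Theorem~\ref{nogo}.
\end{proof}

\subsection{Proof of Theorem \ref{nogo}}\label{ssec:nogo}

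For a ring $\Lambda$ with involution in which $2$ is invertible, let
$L^m(\Lambda)$ be the cobordism group of $m$-dimensional symmetric Poincar\'e
complexes of finitely generated free $\Lambda$-modules. We use the following
facts.
\begin{itemize}
\item[(a)] The groups $L^m(\Lambda)$ are $4$-periodic, so that arbitrary
bounded complexes may be used, and they agree with the quadratic $L$-groups.
A symmetric structure is determined by the homotopy class of its duality map.
Homotopy equivalent Poincar\'e complexes have the same class. A complex $E$ has
class zero if it has a degreewise split free subcomplex $E'$ on which the form
vanishes, and such that the form identifies $E/E'$ with the dual of $E'$. The
group $L^0(k)$ is the Witt group of $k$. See \cite{R2}.
\item[(b)] Let $\Lambda_m=k[\Z^m]$, with involution $g\mapsto g^{-1}$. The
product with the symmetric Poincar\'e complex $\Sigma$ of the circle is a split
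injection $L^m(\Lambda_m)\to L^{m+1}(\Lambda_{m+1})$.
\end{itemize}
Statement (b) is the Novikov--Ranicki splitting
$L^h_{m+1}(\Lambda[z,z^{-1}])\cong L^h_{m+1}(\Lambda)\oplus L^p_m(\Lambda)$
\cite{R1}, in the form given in \cite{R3,MR}. The decorations $h$ and $p$ agree
here, because $\widetilde K_0(\Lambda_m)=0$.

\begin{proof}[Proof of Theorem \ref{nogo}]
Choose $N_0$ so that, for $N\geq N_0$, the covering $\R^n\to T_N$ is an
isometry on all balls of radius $10(R+1)$. Suppose that $V$ is a linear model
on $T_N$ of range $\leq R$. We identify the deck group with $\Z^n$ and put
$\Lambda=\Lambda_n$.

Let $\widetilde V$ be the direct sum, over the simplices of $\R^n$, of the
spaces $V_\sigma$ attached to their images. It is a finitely generated free
$\Lambda$-module. Each map of range $\leq3(R+1)$ has a unique equivariant lift
of the same range, and lifting preserves the identities of
Definition~\ref{def:linear}. Hence $\widetilde V$ is a bounded complex. The
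lifted pairing defines a $\Lambda$-valued hermitian form
$\sum_g\la x,gy\ra g$. This form is unimodular, since the inverse pairing also
lifts. Finally, the lifts of $a$, $j$ and the three homotopies show that
\begin{equation}\label{class}
[\widetilde V]=[(\widetilde C,\varphi)\otimes\g]\in L^n(\Lambda).
\end{equation}

The left hand side is zero. Indeed, the elements of degree $>n/2$ form a
subcomplex $E'$ on which the pairing vanishes. Since $n$ is odd, the quotient
$\widetilde V/E'$ consists of the degrees $<n/2$, and the pairing identifies it
with the dual of $E'$.

We compute the right hand side. The complex $\widetilde C$ consists of the
cochains of $\R^n$ with finite support. Up to a shift, it is a free resolution
of the trivial $\Lambda$-module $k$. The same is true of its dual, and of
$\Sigma^{\otimes n}$. Homotopy classes of maps between two such resolutions
are scalars. By Lemma~\ref{pd}, the scalar defined by $\varphi$ is nonzero. So,
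by (a), the complex $(\widetilde C,\varphi)$ is equivalent to
$\Sigma^{\otimes n}$ with its form multiplied by some $c\in k^\times$.

Thus the right hand side of \eqref{class} is the image of the Witt class of
$(\g,c\,(\,,\,))$ under the composite
\[
L^0(k)\longrightarrow L^1(\Lambda_1)\longrightarrow\cdots\longrightarrow
L^n(\Lambda_n).
\]
This composite is injective by (b). Therefore $\g$ is split, contrary to the
hypothesis.
\end{proof}

\begin{Rem}
The obstruction persists for rules which are defined only on the
triangulations of one manifold, such as $S^3$. Arbitrarily large pieces of the
periodic triangulation of $\R^n$ occur in these triangulations. Since the
required identities are local, such rules would define linear models of
bounded range on all large tori.
\end{Rem}

\section{Simplicial Chern--Simons Theory}\label{sec:cs}

In this section $n=3$, the field $k$ is $\R$ or $\C$, and $\g$ is a Lie algebra
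with a nondegenerate symmetric invariant form. We denote the inverse form by
$t\in\Sym^2\g$. We first recall effective actions and state the result. We
then construct a propagator by a rule, and use it to quantize the model
\eqref{split}.

\subsection{Effective Actions}

Let $E$ be a finite dimensional complex of fields, and let $\pi\in\Sym^2E$ be a
cocycle of degree $1$. Contraction with $\pi$ is a second order operator
$\Delta_\pi$ on the formal functions on $E$. An \emph{interaction} is a series
$I\in\widehat{\Sym}(E^*)[[\hbar]]$ of degree $0$, whose terms of order $\ell$
in $\hbar$ and $m$ in the fields have $2\ell+m\geq3$, and such that
\begin{equation}\label{qme}
(d+\hbar\Delta_\pi)\,e^{I/\hbar}=0 .
\end{equation}
Suppose that $E=V[1]$ and that $\pi$ is the inverse of a pairing on $V$. Let
$S_0=\frac12\la A,dA\ra$ be the Hamiltonian of $d$. Then $\Delta_\pi S_0=0$ for
degree reasons, so \eqref{qme} is the quantum master equation
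$\frac12\{S,S\}+\hbar\Delta_\pi S=0$ for $S=S_0+I$.

Assume that $\pi$ induces a nondegenerate tensor $\pi_\cH$ on the cohomology
$\cH$ of $E$. A \emph{gauge} is a linear choice of representatives
$i\colon\cH\to E$, together with $\kappa\in\Sym^2E$ such that
$d\kappa=\pi-(i\otimes i)\pi_\cH$. Let $\partial_\kappa$ be contraction with
$\kappa$, with the sign for which conjugation by $e^{\hbar\partial_\kappa}$
takes $d+\hbar\Delta_\pi$ to $d+\hbar\Delta_{\pi-d\kappa}$. The
\emph{effective action}
\[
I^{\mathrm{eff}}=\hbar\log\big(i^*e^{\hbar\partial_\kappa}e^{I/\hbar}\big)
\]
satisfies \eqref{qme} on $\cH$. For a gauge coming from a Hodge decomposition
of $V$, it is the usual normalized BV integral \cite{C,CM}. A \emph{homotopy}
of interactions is an interaction over the polynomial forms $k[\tau,d\tau]$,
with $d$ replaced by $\mathbf d=d+d_\tau$.

\begin{Lem}\label{gauge}
Up to homotopy, $I^{\mathrm{eff}}$ does not depend on the gauge.
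\end{Lem}

\begin{proof}
It suffices to join two gauges $(i_0,\kappa_0)$ and $(i_1,\kappa_1)$ by gauges
over $k[\tau,d\tau]$. Write $i_1-i_0=dy$, and put $i=i_0+\mathbf d(\tau y)$.
Then $(i\otimes i-i_0\otimes i_0)\pi_\cH=\mathbf d\mu$ for some $\mu$ vanishing
at $\tau=0$. The path $(i,\kappa_0-\mu)$ reduces us to the case $i_0=i_1$.

Now $\kappa_1-\kappa_0=d\nu+(i_0\otimes i_0)c$, with $c\in\Sym^2\cH$. The path
$\kappa_0+\mathbf d(\tau\nu)$ removes the first term. As $\pi_\cH$ is
nondegenerate, there is an endomorphism $L$ of $\cH$, of degree $-1$, with
$(L\otimes1+1\otimes L)\pi_\cH=-c$. The path
$\big(i_0(1+d\tau L),\ \kappa_0+\tau(i_0\otimes i_0)c\big)$ removes the second
term.
\end{proof}

We next recall the continuum theory \cite{AS,K2,BC}. Let $M$ be a closed
oriented Riemannian $3$-manifold, and let $\Conf_r(M)$ be its compactified
configuration space of $r$ points. The boundary of $\Conf_2(M)$ is the unit
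tangent bundle. It carries the global angular form $\psi$ of the Levi-Civita
connection. This form is closed, has fiber integral $1$, and is odd under the
antipodal map. It is the Chern--Weil image of an $SO(3)$-equivariant form on
$S^2$.

Call a $2$-form $\eta$ on $\Conf_2(M)$ \emph{admissible} if it restricts to
$\psi$ on the boundary and is odd under the exchange of the two points. For
$A\in\Omega(M)\otimes\g[1]$, put
\begin{equation}\label{graphs}
\Phi_\eta(A)=\sum_\Gamma\frac{\hbar^{b_1(\Gamma)}}{|\Aut\Gamma|}
\int_{\Conf_{r(\Gamma)}(M)}\omega_\Gamma(\eta,A).
\end{equation}
Here $\Gamma$ runs through the connected trivalent graphs with legs in which no
edge joins a vertex to itself, and $r(\Gamma)\geq1$ is the number of vertices.
The integrand has a factor $\eta\otimes t$ for each edge and a factor $A$ for
each leg. These are contracted with the tensor $([x,y],z)$ at each vertex. We
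use the usual Koszul signs, as in \cite{CM}.

Choose forms representing $H^*(M)$. A \emph{propagator} is an admissible form
whose differential is the K\"unneth representative of the diagonal class
built from these forms. For a propagator $\eta$, the restriction of
$\Phi_\eta$ to $H^*(M)\otimes\g[1]$ is the \emph{perturbative Chern--Simons
action} at the trivial connection. After a framing correction to its constant
term, this series is the source of the perturbative invariants of $M$; see
\cite{BC,CM,I}.

\begin{Def}[Simplicial Chern--Simons Theory]
A \emph{simplicial Chern--Simons theory} for $\g$ is a local linear model $V$,
with a solution $S=S_0+I$ of the quantum master equation on $V[1]$ for each
$K$, such that the following holds.
\begin{itemize}
\item Each coefficient of $I$, of given order in $\hbar$ and in the fields, is
a rule. For the constant terms, this means a sum over the simplices of numbers
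given by a rule.
\item The effective action is homotopic to the perturbative Chern--Simons
action of $|K|$, for some smooth structure, metric and propagator.
\end{itemize}
\end{Def}

\begin{Thm}\label{cs}
A simplicial Chern--Simons theory for $\g$ exists if and only if $\g$ is split.
In that case one may take $V$ as in \eqref{split}, and the term of $I$ of order
$\ell$ in $\hbar$ and $m$ in the fields has range at most a constant times
$2\ell+m$.
\end{Thm}

Necessity follows from Theorem~\ref{nogo}. Sufficiency is proved in subsection
\ref{ssec:proofcs}.

\subsection{A Propagator of Finite Range}

We shall often use the following principle. Suppose that a choice is to be made
at a simplex, or at a pair of nearby simplices, from a nonempty convex set
which depends only on a neighborhood of bounded radius. Then it can be made by
a rule. Indeed, we choose once for each isomorphism class of neighborhoods, and
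average over the finite automorphism group.

Let $U_\sigma$ be the open star of $\sigma$. We use the standard smoothing of a
triangulated $3$-manifold; compare \cite[Section~3.10]{T}.

\begin{Lem}\label{smooth}
There are rules giving a smooth structure $M$ on $|K|$, a Riemannian metric,
and a smooth partition of unity $\lambda_v$ with support in the open stars of
the vertices. The simplices of $K$ are Lipschitz simplices of $M$.
\end{Lem}

\begin{proof}
Make all the tetrahedra regular with unit edges. This defines a flat structure
off the $1$-skeleton. Near an open edge, use cylindrical coordinates with the
total angle rescaled to $2\pi$. We obtain a smooth structure off the vertices,
for which the dilations about a vertex and the distance to it are smooth. A
small sphere around a vertex is now a smooth $2$-sphere, and the automorphism
group of the link acts smoothly on it. By uniformization, it has an invariant
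round metric. Choose one for each isomorphism class of links, and take the cone
on it as a chart at the vertex. All these charts are locally bi-Lipschitz for
the piecewise flat metric.

Let $x_v$ be the barycentric coordinates. Choose a smooth function
$\chi\geq0$ which is $0$ on $(-\infty,-\frac1{10}]$ and $1$ on
$[-\frac1{20},\infty)$. Let $\lambda_v$ be the functions
$\prod_w\chi(x_v-x_w)$, divided by their sum. The largest coordinate at a point
is at least $\frac14$, so $\lambda_v$ has support in $U_v$. Near an interior
point of a simplex $\sigma$, these functions depend only on the differences
$x_v-x_w$ with $v,w\in\sigma$. These differences are affine functions of the
orthogonal projection to $\sigma$. Hence $\lambda_v$ is smooth.

Finally, choose metrics $g_v$ on the sets $U_v$ by a rule, and take
$\sum\lambda_vg_v$.
\end{proof}

From now on, $W\colon C\to\Omega(M)$ denotes the Whitney map formed with the
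functions $\lambda_v$. It is the pullback of the previous one along the map
$|K|\to|K|$ with coordinates $\lambda_v$. That map preserves each closed
simplex, so it has degree one on each of them. Therefore $\rho W=1$ and
$\int Wc\wedge Wc'=\varphi(c,c')$ still hold.

\begin{Lem}\label{prop}
There are rules giving an admissible form $\eta$ and a graded antisymmetric
cocycle $\theta\in(C\otimes C)^3$, with the following properties.
\begin{enumerate}
\item The form $\eta$ is supported within a distance of the diagonal which is
bounded independently of $K$.
\item We have $d\eta=(W\otimes W)\theta$.
\item The self-adjoint chain map $\vartheta\colon D\to C$ defined by $\theta$
is a homotopy inverse of $\varphi$ in $\mathcal R$.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose numbers $\epsilon_v>0$ by a rule, so that for $x$ in the support of
$\lambda_v$, the map $\exp_x$ embeds the ball of radius $\epsilon_v$ into
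$U_v$. Put $\epsilon=\sum\lambda_v\epsilon_v$. In the coordinates
$(x,\exp_xu)$, pull $\psi$ back radially and multiply it by a fixed cutoff
function of $|u|/\epsilon(x)$. Let $\eta'$ be the odd part of the result. It is
admissible and closed near the boundary. Thus $\Theta=d\eta'$ is a smooth
closed form on $M\times M$, supported in $\bigcup U_v\times U_v$.

We apply Weil's proof of the de Rham theorem to $\Theta$. Consider the
\v{C}ech--de Rham complex
$\bigoplus_{\sigma,\sigma'}\Omega(U_\sigma\times U_{\sigma'})$, with total
differential $d_{\mathrm{tot}}$. Let $c_\sigma$ be the cochain dual to
$\sigma$. The form $Wc_\sigma$ has compact support in $U_\sigma$, so
\[
P(\alpha)=\sum_{\sigma,\sigma'}(Wc_\sigma\times Wc_{\sigma'})\wedge
\alpha_{\sigma\sigma'}
\]
defines a chain map to $\Omega(M\times M)$. It is a left inverse of
restriction, and on constant components it is $W\otimes W$.

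The sets $U_\sigma\times U_{\sigma'}$ are contractible. Taking primitives three
times, we write the restriction of $\Theta$ as
$\theta+d_{\mathrm{tot}}\alpha$, where $\theta$ has constant components. We
choose the primitives by a rule, and take zero as the primitive of zero. Then
only pairs $\sigma,\sigma'$ at bounded distance occur. With $\zeta=P(\alpha)$
we get
\[
\Theta=(W\otimes W)\theta+d\zeta .
\]
Replace $\theta$ and $\zeta$ by their odd parts. Then $\zeta$ pulls back to
zero on the diagonal. So $\eta=\eta'-\zeta$ is admissible and satisfies (1) and
(2).

Let $H$ be the operator on $\Omega(M)$ with integral kernel $\eta$, and define
$W^*\colon\Omega(M)\to D$ by $(W^*\gamma)(c)=\int\gamma\wedge Wc$. Apply
Stokes' formula along the fibers of $\Conf_2(M)\to M$. The boundary term is the
identity, since $\psi$ has fiber integral $1$. With the usual signs for
kernels, we find
\[
dH+Hd=1-W\vartheta W^* .
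\]
Since $\rho W=1$ and $W^*W=\varphi$, the rule $\rho HW$ is a homotopy between
$1$ and $\vartheta\varphi$. Together with Lemma~\ref{pd}, this proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{cs}}\label{ssec:proofcs}

We first solve the master equation on $C\otimes\g[1]$, for the tensor
$\theta\otimes t$, which may be degenerate. The argument is the Stokes
computation of \cite{K2,BC}.

\begin{Lem}\label{stokes}
The series $J(A)=\Phi_\eta(WA)$ satisfies
$(d+\hbar\Delta_{\theta\otimes t})\,e^{J/\hbar}=0$.
\end{Lem}

\begin{proof}
Apply Stokes' formula to the integrals in \eqref{graphs}. The terms in which
the differential falls on a leg add up to $dJ$. If it falls on an edge, then by
Lemma~\ref{prop}(2) the edge is cut into two legs, which are contracted with
$\theta\otimes t$. The separating edges give $\frac12\{J,J\}$, and the other
edges give $\hbar\Delta_{\theta\otimes t}J$. The only terms of
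$\Delta_{\theta\otimes t}J$ that are not obtained in this way join two legs at
the same vertex. They vanish, because $t$ is symmetric and the bracket is
antisymmetric. So we must show that the boundary terms add up to zero.

Consider the face on which a set of $q\geq2$ vertices collide, and let $e$ be
the number of edges between them. This face is a bundle whose fiber is the
compactified space of $q$ points in $\R^3$ modulo translation and scaling. The
fiber has dimension $3q-4$. The $e$ edges contribute pullbacks of $\psi$, and
all the other factors come from the base. The fiber integral of the product of
the forms $\psi$ is the Chern--Weil image of an invariant polynomial on
$\mathfrak{so}(3)$. Hence it is a polynomial in the Pontryagin form of $M$,
which vanishes in dimension three. So the fiber integral is a constant. This
constant is zero unless $2e=3q-4$, and it can be computed on one fiber, where
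$\psi$ is the normalized area form of $S^2$.

Suppose that $q\geq3$ and $2e=3q-4$. A double edge makes the integrand zero on
the fiber, so we assume there is none. Some vertex $x$ meets at most two of the
$e$ edges. If it meets at most one, then the integrand is pulled back from a
space of smaller dimension. If it meets two, with other ends $y$ and $z$, then
$x\mapsto y+z-x$ preserves the integrand and reverses the orientation. In
either case the constant is zero.

If $q=2$, then $e=1$ and the constant is $1$. The face contributes the integral
for the graph in which this edge is contracted. That graph has one four-valent
vertex, and it arises from three trivalent graphs. Their contributions cancel
by the Jacobi identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cs}]
Let $\g=\fl\oplus\fl'$ be split, and let $V$ be as in \eqref{split}. Put
\[
a=1\oplus\varphi\colon C\otimes\g\to V,\qquad
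j=1\oplus\vartheta\colon V\to C\otimes\g .
\]
By Lemma~\ref{prop}(3), this is a local linear model. Let $\pi$ be the inverse
of its pairing. Identify $V$ with its dual by the pairing. Since $\vartheta$ is
self-adjoint, the transpose of $j$ is the map $D\otimes\g\to V$ which is
$\vartheta$ on $D\otimes\fl$ and the identity on $D\otimes\fl'$. Its composite
with $j$ is $\vartheta\otimes1$. This means that
\begin{equation}\label{push}
(j\otimes j)\pi=\theta\otimes t .
\end{equation}
Hence $j^*$ intertwines $d+\hbar\Delta_{\theta\otimes t}$ with
$d+\hbar\Delta_\pi$. By Lemma~\ref{stokes}, the action
\[
S(A)=\tfrac12\la A,dA\ra+\Phi_\eta(WjA)
\]
satisfies the quantum master equation.

A graph with $\ell$ loops and $m$ legs has $2\ell+m-2$ vertices. It is
connected, so by Lemma~\ref{prop}(1) its integrand is supported on
configurations whose diameter is at most a constant times $2\ell+m$. Since
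$\eta$, $W$ and $j$ are rules, so is its contribution to $S$. If $m=0$, we
insert $1=\sum\lambda_v$ at one vertex to write the integral as a sum of local
terms.

It remains to compute the effective action. By \eqref{push}, the
quasi-isomorphism $j$ takes a gauge for $V[1]$ to a gauge for $C\otimes\g[1]$,
and the effective actions of $j^*J$ and $J$ in these gauges are equal. By
Lemma~\ref{gauge}, we may use any gauge for $J$. Choose representatives
$i\colon H^*(K)\to C$. By Lemma~\ref{prop}(3), the class $\theta_H$ of $\theta$
is the inverse of the intersection pairing, that is, the diagonal class. Choose
a graded antisymmetric $\kappa\in C\otimes C$ with
$d\kappa=\theta-(i\otimes i)\theta_H$, and take the gauge
$(i\otimes1,\kappa\otimes t)$.

By Wick's theorem, the operator $e^{\hbar\partial_{\kappa\otimes t}}$ joins
pairs of legs in all possible ways. As before, joining two legs at one vertex
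gives zero. The effective action is therefore $\Phi_{\widehat\eta}$, restricted
to the representatives $Wi$, where
\[
\widehat\eta=\eta-(W\otimes W)\kappa .
\]
The form $\widehat\eta$ is admissible, and
$d\widehat\eta=(Wi\otimes Wi)\theta_H$. So it is a propagator, and the
effective action is the perturbative Chern--Simons action of $M$.
\end{proof}

\begin{Rem}\label{scope}
In simplicial $BF$ theory, one bound on the range serves for all the Taylor
coefficients \cite{M2,CMR}. Theorem~\ref{nogo} excludes a Chern--Simons theory
of that kind when $\g$ is not split. We have not determined for which split
$\g$ one exists. The classical formulas of Theorem~\ref{main} are defined over
the ground field, whereas the quantum action above involves real integrals.
Finally, Definition~\ref{def:linear} requires the auxiliary fields to be
removable by homotopies of finite range. Thus Theorem~\ref{nogo} does not apply
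to regularizations with massive propagating fields, such as
Maxwell--Chern--Simons theory.
\end{Rem}

\end{document}
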